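\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cube}[1]{\{-1,1\}^{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\title{Sharp stability estimates for the Chow parameters problem\\
and for integer approximation of Boolean halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

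\begin{document}
\maketitle

\begin{abstract}
A Boolean halfspace is determined, among all functions with values in $[-1,1]$, by its Fourier coefficients of degree at most one. It is shown that the accuracy $\eps^{\frac12\log_2\log_2(1/\eps)+O(1)}$ in these coefficients is sufficient, and in general necessary, to determine it up to an error $\eps$. The size of the integer weights needed to approximate a halfspace in $n\ge\log_2(1/\eps)$ variables is found to be $\sqrt n\,(1/\eps)^{\frac12\log_2\log_2(1/\eps)+O(1)}$. This closes two gaps left by De, Diakonikolas, Feldman, and Servedio. The proofs combine a growth estimate for bang-bang controls with a new inverse Littlewood--Offord theorem.
\end{abstract}

\section{Introduction}

This article is concerned with the stable recovery of a Boolean halfspace from its Chow parameters. A \emph{halfspace} is a function $f(x)=\sign(w_0+w\cdot x)$ on $\cube{n}$. For $g\colon\cube{n}\to[-1,1]$ and uniformly distributed $x$, the vector of \emph{Chow parameters} and the distance to $f$ are
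\[
\chi(g)=\E[g(x)\,(1,x)]\in\R^{n+1},\qquad \dist(f,g)=\tfrac12\,\E|f-g|.
\]
For a tolerance $\eps>0$ we investigate the extremal problem
\begin{equation}\label{P}\tag{$P$}
\text{Minimize } |\chi(f)-\chi(g)|\quad\text{subject to}\quad
\left\{
\begin{aligned}
&n\ge1,\\
&f \text{ is a halfspace on }\cube{n},\\
&{-1}\le g\le1\ \text{ on }\cube{n},\\
&\dist(f,g)\ge\eps,
\end{aligned}
\right.
\end{equation}
and denote its infimum by $\delta(\eps)$. Chow \cite{Chow} proved that $\chi(f)=\chi(g)$ forces $f=g$. The number $\delta(\eps)$ says how precisely the parameters must be known for this conclusion to survive up to an error $\eps$. The question arises in the design of weighted voting games with prescribed power indices, and in learning from examples of which only one coordinate is visible; see \cite{BDJKS,OS}.

A companion problem concerns integer weights. Let $W(n,\eps)$ be the least number such that every halfspace on $\cube{n}$ agrees, with probability at least $1-\eps$, with a halfspace whose coefficient vector $(w_0,w)$ is integral and has Euclidean norm at most $W(n,\eps)$.

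Our purpose is to determine both quantities up to factors polynomial in $1/\eps$. Writing $\eps=2^{-k}$, we prove for $k\ge6$ and an absolute constant $C$ that
\begin{align}
C^{-k}k^{-k/2}&\le\delta(\eps)\le C^{k}k^{-k/2},\label{eq:main-delta}\\
C^{-k}k^{k/2}\sqrt n&\le W(n,\eps)\le C^{k}k^{k/2}\sqrt n\qquad(n\ge k).\label{eq:main-W}
\end{align}
For $n<k$ the approximation has to be exact, and $W(n,\eps)=n^{n/2}2^{O(n)}$ is classical. There the upper bound is due to Muroga, Toda, and Takasu \cite{MTT}, and the lower bound to H{\aa}stad \cite{Hastad} and Alon and Vu \cite{AV}.

Both problems have been approached in a series of papers, summarized in Table~\ref{tab:results}. The first lower bound for \eqref{P} that is free of $n$ was found by O'Donnell and Servedio \cite{OS}. The strongest earlier results known to us are those of De, Diakonikolas, Feldman, and Servedio \cite{DDFS}, who refined a geometric argument of Goldberg \cite{Goldberg}. They obtained the exponent $O(k^3)$ in both problems. They also noted that H{\aa}stad's example rules out exponents of smaller order than $k\log k$ (see also \cite{Servedio}), and left the correct order open. Later work treats polynomial threshold functions, with much weaker bounds \cite{DK}, and robust learning from complete examples \cite{CKSV}, which uses more information than the Chow parameters.

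\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Source & Lower bound for $|\chi(f)-\chi(g)|$ & Upper bound for $W(n,\eps)$\\
\midrule
\cite{Goldberg} & $(\eps/n)^{O(k\log(n/\eps))}$ & --\\
\cite{OS}, \cite{Servedio} & $2^{-\widetilde O(\eps^{-2})}$ & $\sqrt n\,2^{\widetilde O(\eps^{-2})}$\\
\cite{DS} & -- & $n^{O(1)}\,2^{\widetilde O(\eps^{-2/3})}$\\
\cite{DDFS} & $2^{-O(k^3)}$ & $\sqrt n\,2^{O(k^3)}$\\
Theorems~\ref{thm:chow} and~\ref{thm:weights} & $2^{-\frac12k\log_2k-O(k)}$ & $\sqrt n\,2^{\frac12k\log_2k+O(k)}$\\
\bottomrule
\end{tabular}
\caption{Estimates for $\eps=2^{-k}$. The last row is optimal up to the terms $O(k)$ by Theorems~\ref{thm:ex-chow} and~\ref{thm:ex-weights}.}
\label{tab:results}
\end{table}

Our starting point is the treatment of bang-bang controls by Bonifacius, Pieper, and Vexler \cite[Section~3.3]{BPV}, which builds on \cite{CWW}. There, a control is determined by the sign of a switching function whose zero set is null. This yields a modulus $\Psi$ for the measure of the set where the switching function is small, and $\Psi$ turns the first variation into a growth estimate in $L^1$. In \eqref{P} the halfspace plays the role of the control, $\chi$ that of the observation, and $\ell=w_0+w\cdot x$ that of the switching function. In the Boolean setting, testing $f-g$ with $\ell$ goes back to Chow, and its combination with anti-concentration to \cite{OS}.

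In contrast to \cite{BPV}, where the switching function is unique up to scaling, a halfspace has many representations. We use this freedom, as is also done in \cite{DS}, to select one with a good modulus. We show that every halfspace $f$ admits an affine function $\ell$ with
\begin{equation}\label{eq:intro-Psi}
\PP\big(f\ell<C^{-k}k^{-k/2}\,\|\ell\|_{L^2}\big)\le2^{-k},
\end{equation}
and such that $f\ell$ is negative only on a far smaller set. Both the lower bound in \eqref{eq:main-delta} and the upper bound in \eqref{eq:main-W} follow quickly from this.

The main new ingredient behind \eqref{eq:intro-Psi} is Theorem~\ref{thm:inverse}, which describes the affine functions that are small with probability $2^{-k}$. Statements of this kind are called inverse Littlewood--Offord theorems; see \cite{AZ,TV,RV,NV}. The version needed here has no exceptional coefficients, does not involve $n$, and has a precise dependence on $k$. It is proved by building a triangular system of approximate integer relations among the coefficients and replacing each relation by an average, whose length is controlled by entropy. The representation is then chosen by the vertex argument of \cite{MTT}, applied in dimension $O(k)$ instead of $n$.

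We add a comment on the scope of \eqref{eq:main-delta}. The upper bound is attained already by Boolean functions $g$, but we do not claim that it is attained when $g$ is also a halfspace. On the algorithmic side, \eqref{eq:main-delta} reduces the running time of the reconstruction method of \cite{DDFS} from $\widetilde O(n^2)(1/\eps)^{O(\log^2(1/\eps))}$ to $\widetilde O(n^2)(1/\eps)^{O(\log\log(1/\eps))}$.

Section~\ref{sec:notation} fixes the notation. The growth estimate and the inverse theorem are established in Section~\ref{sec:problem}. In Section~\ref{sec:estimates} we construct the representation and derive the two estimates, and Section~\ref{sec:examples} shows that they are sharp. Standard inequalities and the algorithmic consequence are collected in the appendices.

\section{Notation and main assumptions}\label{sec:notation}

The symbols $x$ and $x'$ denote independent uniformly distributed points of $\cube{n}$, and $\sign 0=1$. We write $|\cdot|$ for the Euclidean norm of a vector and for the cardinality of a set. An affine function $\ell(x)=w_0+w\cdot x$ has the norm
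\[
\|\ell\|=(\E\,\ell^2)^{1/2}=(w_0^2+|w|^2)^{1/2}.
\]
We call $\ell$ a \emph{switching function} of $f$ if $f\ell>0$ on the whole cube. Every halfspace has one, since a small positive number may be added to $w_0$.

For $0\le j\le n$ we identify $\R^j$ and $\Z^j$ with the vectors in $\R^n$ and $\Z^n$ supported on the first $j$ coordinates. If $A$ is a matrix, then $A_j$ is its $j$th column and $A_I$ the submatrix of columns with index in $I$. Empty determinants and products equal one. The letter $C$ stands for a sufficiently large absolute constant, not necessarily the same in different formulas.

The following is in force in all statements below.
\begin{assumption}
The parameter $k\ge6$ is a real number, and $\eps=2^{-k}$.
\end{assumption}
Shifting $k$ by a bounded amount changes $k^{k/2}$ by a factor of at most $C^k$. We use this without further mention.

\section{The Chow parameters problem}\label{sec:problem}

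We first reduce \eqref{P} to an estimate for the set on which an affine function is small. Then we analyze the affine functions for which this set is large.

\subsection{A growth condition}

The next result is the growth estimate of \cite[Section~3.3]{BPV}, adapted to the cube. The additional term allows $\ell$ to have the wrong sign on a small set.

\begin{proposition}\label{prop:growth}
Let $f\colon\cube{n}\to\{-1,1\}$, let $\ell\ne0$ be affine, and set $\Psi(t)=\PP(f\ell<t)$. For all $g\colon\cube{n}\to[-1,1]$ and $t>0$ we have
\[
|\chi(f)-\chi(g)|\ge\frac{2t}{\|\ell\|}\big(\dist(f,g)-\Psi(t)\big)-2\sqrt{\Psi(0)}.
\]
\end{proposition}

\begin{proof}
Since $f-g=|f-g|f$ and $|f-g|\le2$,
\begin{align*}
\|\ell\|\,|\chi(f)-\chi(g)|\ge\E[(f-g)\ell]
&\ge t\,\E\big[|f-g|\one_{\{f\ell\ge t\}}\big]-2\,\E\big[|\ell|\one_{\{f\ell<0\}}\big]\\
&\ge2t\big(\dist(f,g)-\Psi(t)\big)-2\|\ell\|\sqrt{\Psi(0)}.
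\end{align*}
The first and the last step use the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
If $\ell$ is a switching function of $f$, then $\Psi(t)=0$ for small $t>0$, and Chow's theorem follows. An arbitrary switching function gives no uniform bound, as $x_1+x_2+\tau$ with small $\tau>0$ shows.
\end{remark}

\subsection{Structure of concentrated affine functions}

\begin{theorem}\label{thm:inverse}
Let $\ell(x)=w_0+w\cdot x$ satisfy $\PP(|\ell|\le1)\ge2^{-k}$. Then there are an integer $0\le r\le2k$, a matrix $A\in\Z^{r\times n}$ of rank $r$, and vectors $a\in\R^r$, $u\in\R^n$ with $w=A^\top a+u$ such that
\begin{align}
\det(AA^\top)\,(1+|u|^2)&\le C^k\,k^{k-r},\label{eq:inverse-det}\\
\PP(Ax=Ax')&\ge\tfrac12\,4^{-k}.\label{eq:inverse-collision}
\end{align}
\end{theorem}

\begin{remark}
Up to the error $u$, all coefficients $w_j$ are thus integer combinations of $r$ real numbers. The factor $k^{-r}$ in \eqref{eq:inverse-det} will compensate the cost of Hadamard's inequality in dimension $r+1$. This is what produces the sharp constant $\frac12$ in the exponents.
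\end{remark}

The proof needs some notation and three propositions, in all of which $\ell$ is as in the theorem. We equip $\R^n$ with the Hilbert norm
\[
|z|_w=\big(|z|^2+(w\cdot z)^2\big)^{1/2}
\]
and write $d_w(z,U)$ for the distance from $z$ to a subspace $U$ in this norm. Let $X$ be uniformly distributed on $S=\{x\in\cube{n}\colon|\ell(x)|\le1\}$. Let $\F_j$ be the $\sigma$-algebra generated by $X_{j+1},\dots,X_n$, and put
\[
\Delta_j=X_j-\E[X_j\mid\F_j],\qquad v_j=\E\,\Delta_j^2\in[0,1].
\]
Finally, we set
\[
J=\{j\colon v_j\ge1/k\},\qquad b=n-|J|,\qquad \bar z^j=v_j^{-1}\,\E[\Delta_jX]\quad(j\in J).
\]
The $j$th coordinate of $\bar z^j$ equals one, so $|\bar z^j|_w\ge1$. On average these vectors are not much longer.

\begin{proposition}\label{prop:entropy}
We have $b\le2k$ and $\prod_{j\in J}|\bar z^j|_w^2\le e^{4k+1}k^{k-b}$.
\end{proposition}

\begin{proof}
Let $H$ denote entropy in bits. The entropy of a random sign is at most its standard deviation; see Lemma~\ref{lem:standard}(v). Hence the chain rule and Jensen's inequality give
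\[
n-k\le H(X)=\sum_{j=1}^nH(X_j\mid X_{j+1},\dots,X_n)\le\sum_{j=1}^n\sqrt{v_j},
\]
that is,
\begin{equation}\label{eq:deficiency}
\sum_{j=1}^n(1-\sqrt{v_j})\le k.
\end{equation}
Each $j\notin J$ contributes at least $1/2$ to this sum, so $b\le2k$.

Define $s_j\in[0,\frac12\ln k]$ by $e^{-2s_j}=\max\{v_j,1/k\}$. From $e^{-s}\le1/(1+s)$ we get
\[
s_j\le(1+s_j)(1-e^{-s_j})\le(1+\tfrac12\ln k)(1-\sqrt{v_j}).
\]
Summing over $j$ and using \eqref{eq:deficiency}, we obtain
\begin{equation}\label{eq:prod-v}
k^b\prod_{j\in J}v_j^{-1}=\exp\Big(2\sum_{j=1}^ns_j\Big)\le e^{2k}k^k.
\end{equation}

For $i<j$ the variable $\Delta_j$ is $\F_i$-measurable and $\E[\Delta_i\mid\F_i]=0$. Therefore the variables $\Delta_j/\sqrt{v_j}$, $j\in J$, are orthonormal. They have mean zero, so $w\cdot\E[\Delta_jX]=\E[\Delta_j\ell(X)]$. We apply Bessel's inequality to each of $X_1,\dots,X_n,\ell(X)$, all of which are bounded by one, and add the results:
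\[
\sum_{j\in J}v_j|\bar z^j|_w^2
=\sum_{j\in J}\frac1{v_j}\Big(\sum_{i=1}^n\E[\Delta_jX_i]^2+\E[\Delta_j\ell(X)]^2\Big)\le n+1.
\]
Since $t\le e^{t-1}$, it follows that $\prod_{j\in J}v_j|\bar z^j|_w^2\le e^{n+1-|J|}\le e^{2k+1}$. Together with \eqref{eq:prod-v} this proves the claim.
\end{proof}

The vectors $\bar z^j$ need not be integral, but they will turn out to be averages of integer vectors. For $1\le j\le n$ let $X'$ be a conditionally independent copy of $X$ given $\F_j$, and set $Z^j=(X-X')/2$. Then $X'$ is again uniform on $S$, the law of $Z^j$ is symmetric, and
\[
Z^j\in\Z^j\cap\{-1,0,1\}^n,\qquad|w\cdot Z^j|\le1.
\]
These random vectors are short modulo any subspace of small codimension.

\begin{proposition}\label{prop:tail}
Let $U\subset\R^j$ be a subspace with $j-\dim U\le2k+1$, and let $D=d_w(Z^j,U)$. Then
\[
\E\big[D\,\one_{\{D>9\sqrt k\}}\big]\le2^{-8k}.
\]
\end{proposition}

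\begin{proof}
The map $z\mapsto(z,w\cdot z)$ embeds $(\R^j,|\cdot|_w)$ isometrically into the Euclidean space $\R^j\times\R$. Let $P$ be the orthogonal projection of that space onto the complement of the image of $U$. Its rank is at most $2k+2$. Define $P_0z=P(z_1,\dots,z_j,0)$ for $z\in\R^n$, and $T=|P_0Z^j|$. Then
\[
D=|P(Z^j,w\cdot Z^j)|\le T+1.
\]
The function $z\mapsto\exp(|P_0z|^2/4)$ is convex and even, and the law of $X$ has density at most $2^k$ with respect to the uniform distribution. Lemma~\ref{lem:projection} therefore yields
\[
\E\,e^{T^2/4}\le\E\,e^{|P_0X|^2/4}\le2^k\cdot2^{k+1}.
\]
If $D>9\sqrt k$, then $T>8\sqrt k$, and so $D\le1+T\le e^{T^2/8}\le e^{T^2/4-8k}$. It remains to note that $2^{2k+1}e^{-8k}\le2^{-8k}$.
\end{proof}

We say that a subspace $U\subset\R^j$ is \emph{saturated in $\R^j$} if
\[
j-\dim U\le2k\qquad\text{and}\qquad d_w(z,U)>18\sqrt k\quad\text{for all }z\in\Z^j\setminus U.
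\]
Modulo a saturated subspace, the average $\bar z^j$ can be replaced by an integer vector at almost no cost.

\begin{proposition}\label{prop:rounding}
Let $j\in J$ and let $U$ be saturated in $\R^{j-1}$. Then there is $z\in\Z^j$ with $z_j=1$ and
\[
d_w(z,U)\le(1+4^{-k})\,|\bar z^j|_w.
\]
\end{proposition}

\begin{proof}
Write $Z=Z^j$ and $E=\{Z_j=1\}$. By symmetry and conditional independence,
\[
2\,\E[Z\one_E]=\E[Z_jZ]=\tfrac14\E[(X_j-X_j')(X-X')]=\tfrac12\E[\Delta_jX]=\tfrac12v_j\bar z^j.
\]
The $j$th coordinate of this identity shows that $\PP(E)=v_j/4\ge1/(4k)$. Consequently,
\begin{equation}\label{eq:average}
\E[Z\mid E]=\bar z^j.
\end{equation}
Let $D=d_w(Z,U)$ and $G=\{D\le9\sqrt k\}$. Proposition~\ref{prop:tail} implies
\[
\PP(G^c\mid E)\le\E[D\one_{G^c}\mid E]\le4k\,2^{-8k}\le\eta,\qquad\eta:=\tfrac14\,4^{-k}.
\]
Let $z$ be a value taken by $Z$ on $E\cap G$. If $z'$ is another one, then $z-z'\in\Z^{j-1}$ and $d_w(z-z',U)\le18\sqrt k$. Since $U$ is saturated, $z-z'\in U$.

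Denote by $\Pi$ the projection with kernel $U$ that is orthogonal with respect to $|\cdot|_w$. We have just seen that $\Pi Z=\Pi z$ on $E\cap G$. Applying $\Pi$ to \eqref{eq:average} gives
\[
\Pi\bar z^j=\PP(G\mid E)\,\Pi z+\E[\Pi Z\,\one_{G^c}\mid E].
\]
As $|\Pi Z|_w=D$ and $|\bar z^j|_w\ge1$, we conclude that
\[
(1-\eta)\,d_w(z,U)\le|\bar z^j|_w+\eta\le(1+\eta)\,|\bar z^j|_w.
\]
The claim follows from $(1+\eta)/(1-\eta)\le1+4\eta$.
\end{proof}

We can now assemble the matrix $A$.

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Suppose first that $n\le4^k$. Starting from the empty list, we construct a list of linearly independent integer vectors in stages $j=1,\dots,n$. Its span $U_j$ after stage $j$ will be saturated in $\R^j$; this holds trivially for $U_0=\{0\}$. Stage $j$ consists of two steps.
\begin{enumerate}
\item[(a)] If $j\in J$, append the vector provided by Proposition~\ref{prop:rounding} for $U=U_{j-1}$. It lies outside $U_{j-1}$, because its $j$th coordinate is one.
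\item[(b)] As long as some $z\in\Z^j$ lies outside the current span and has $d_w$-distance at most $18\sqrt k$ from it, append such a vector.
\end{enumerate}
Step (b) terminates, since the dimension increases each time. By step (a) we have $j-\dim U_j\le b\le2k$. Hence $U_j$ is saturated in $\R^j$.

Put $U=U_n$ and $r=n-\dim U$. Step (a) was carried out $n-b$ times, so exactly $b-r$ vectors were appended in steps (b). In particular $0\le r\le b\le2k$. Let $B$ be the matrix whose columns are the vectors of the list. Their Gram determinant with respect to $|\cdot|_w$ is the product of the squared distances of each vector from the span of its predecessors. Thus Proposition~\ref{prop:entropy} and $n\le4^k$ give
\begin{equation}\label{eq:gram}
\det(B^\top B+B^\top ww^\top B)\le(1+4^{-k})^{2n}\,e^{4k+1}k^{k-b}\,(324k)^{b-r}\le C^kk^{k-r}.
\end{equation}
Let $u=B(B^\top B)^{-1}B^\top w$ be the Euclidean projection of $w$ onto $U$. By the determinant formula for rank one perturbations, the left-hand side of \eqref{eq:gram} equals $\det(B^\top B)(1+|u|^2)$.

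Choose the rows of $A$ to be a basis of the lattice $U^\perp\cap\Z^n$, where $U^\perp$ is the Euclidean complement. Then $\ker A=U$, and $w-u=A^\top a$ for some $a\in\R^r$. The columns of $B$ generate a sublattice of full rank in $U\cap\Z^n$, so Lemma~\ref{lem:lattice} shows that $\det(AA^\top)\le\det(B^\top B)$. This proves \eqref{eq:inverse-det}.

For $j=n$ the points $X$ and $X'$ are independent. By Proposition~\ref{prop:tail} we have $d_w(Z^n,U)\le9\sqrt k$ with probability at least $1/2$. In that case $Z^n\in U$ by saturation, and so $AX=AX'$. Since $\PP(x\in S,\ x'\in S)\ge4^{-k}$, we obtain \eqref{eq:inverse-collision}.

Now let $n$ be arbitrary, and set $I=\{i\colon|w_i|>1\}$. Conditioning on the coordinates outside $I$ and using Lemma~\ref{lem:standard}(iii), we find $|I|\le4^k$. Conditioning on those in $I$ and using Lemma~\ref{lem:standard}(iv), we find $\sum_{i\notin I}w_i^2\le C4^k$. If $I$ is empty, take $r=0$ and $u=w$. Otherwise fix the coordinates outside $I$ so that the conditional probability of $|\ell|\le1$ is at least $2^{-k}$, and apply the first part to the remaining variables. Extend $A$ by zero columns, and extend $u$ by $u_i=w_i$ for $i\notin I$. This multiplies $1+|u|^2$ by at most $1+C4^k$ and affects neither $AA^\top$ nor \eqref{eq:inverse-collision}.
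\end{proof}

\section{A priori estimates}\label{sec:estimates}

\subsection{Choice of the representation}

We will apply Cramer's rule to the integer vectors $(1,Ax)$. This requires the sum of the absolute values of the maximal minors of $A$, whereas \eqref{eq:inverse-det} controls the sum of their squares. We therefore count the nonzero minors. The use of H\"older's inequality below is familiar from inequalities of Hal\'asz type; see \cite{Halasz,FJZ}.

\begin{proposition}\label{prop:bases}
Let $A\in\Z^{r\times n}$ have rank $r$, and let $\mathcal B$ be the family of all sets $I$ with $|I|=r$ and $\det A_I\ne0$. Then $|\mathcal B|\le\PP(Ax=Ax')^{-2}$.
\end{proposition}

\begin{proof}
We may assume $r\ge1$. Let $\lambda_j$ be the fraction of the sets in $\mathcal B$ that contain $j$, so that $\sum_j\lambda_j=r$. Indices with $\lambda_j=0$ are omitted below. Subadditivity of entropy, applied to the indicator vector of a uniformly chosen $I\in\mathcal B$, gives
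\begin{equation}\label{eq:count}
\ln|\mathcal B|\le\sum_j\Big(\lambda_j\ln\frac1{\lambda_j}+(1-\lambda_j)\ln\frac1{1-\lambda_j}\Big)\le\sum_j\lambda_j\ln\frac e{\lambda_j}.
\end{equation}
For $I\in\mathcal B$ define $F_I(\xi)=\prod_{j\in I}|\cos(\pi A_j\cdot\xi)|^{2/\lambda_j}$ on the torus $\R^r/\Z^r$. The map $\xi\mapsto A_I^\top\xi$ is a surjective endomorphism of the torus and hence preserves its measure. Using $\cos s\le e^{-s^2/2}$ for $|s|\le\pi/2$, we get
\[
\int F_I\,d\xi=\prod_{j\in I}\int_{-1/2}^{1/2}(\cos\pi t)^{2/\lambda_j}\,dt\le\prod_{j\in I}\Big(\frac{\lambda_j}\pi\Big)^{1/2}.
\]
Fourier inversion for the integer vector $A(x-x')/2$ and H\"older's inequality now yield
\[
\PP(Ax=Ax')=\int\prod_{j=1}^n\cos^2(\pi A_j\cdot\xi)\,d\xi
\le\int\prod_{I\in\mathcal B}F_I^{1/|\mathcal B|}\,d\xi
\le\prod_j\Big(\frac{\lambda_j}\pi\Big)^{\lambda_j/2}.
\]
Combining this with \eqref{eq:count}, we arrive at $|\mathcal B|\,\PP(Ax=Ax')^2\le(e/\pi)^r\le1$.
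\end{proof}

The following is the precise form of \eqref{eq:intro-Psi}.

\begin{proposition}\label{prop:representation}
Let $f$ be a halfspace and $R\ge1$. There is an affine function $\tilde\ell$ with $\|\tilde\ell\|\le C^kk^{k/2}R$ such that $\Psi(t)=\PP(f\tilde\ell<t)$ satisfies
\[
\Psi(0)\le2e^{-R^2/2},\qquad\Psi(1)\le2^{-k}+2e^{-R^2/2}.
\]
\end{proposition}

\begin{proof}
Let $\ell=w_0+w\cdot x$ be a switching function of $f$. It has no zeros on the cube, so after multiplication by a positive number
\begin{equation}\label{eq:quantile}
\PP(|\ell|<1)<2^{-k}\le\PP(|\ell|\le1).
\end{equation}
Take $r$, $A$, $a$, and $u$ from Theorem~\ref{thm:inverse}. With $p(x)=(1,Ax)\in\Z^{r+1}$ and $\alpha=(w_0,a)$ we have
\[
\ell(x)=\alpha\cdot p(x)+u\cdot x.
\]
Set $M=1+R|u|$, and consider the polyhedron of all $\beta\in\R^{r+1}$ such that, for every $x\in\cube{n}$,
\begin{equation}\label{eq:polyhedron}
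\begin{cases}
\beta\cdot p(x)=\alpha\cdot p(x)&\text{if }|\alpha\cdot p(x)|\le M,\\
\beta\cdot p(x)\ge M&\text{if }\alpha\cdot p(x)>M,\\
\beta\cdot p(x)\le-M&\text{if }\alpha\cdot p(x)<-M.
\end{cases}
\end{equation}
It contains $\alpha$. It contains no line, because the vectors $p(x)$ span $\R^{r+1}$. Hence it has a vertex $\beta$, and we define
\[
\tilde\ell(x)=\beta\cdot p(x)+u\cdot x.
\]

Suppose that $|u\cdot x|\le R|u|=M-1$. In the first case of \eqref{eq:polyhedron} we have $\tilde\ell(x)=\ell(x)$. In the other two, $\ell(x)$ and $\tilde\ell(x)$ have the same sign and $|\tilde\ell(x)|\ge1$. Thus always $f(x)\tilde\ell(x)\ge\min\{|\ell(x)|,1\}$. The estimates for $\Psi$ follow from \eqref{eq:quantile} and Lemma~\ref{lem:standard}(i).

It remains to bound the norm. Let $\Theta\ge1$ be the largest absolute value of a determinant formed by $r+1$ of the vectors $p(x)$. Since $\beta$ is a vertex, there are linearly independent vectors $p(x^0),\dots,p(x^r)$ whose constraints are active, so that $|\beta\cdot p(x^i)|\le M$. Their determinant is a nonzero integer. By Cramer's rule, every $p(x)$ is a linear combination of them with coefficients bounded by $\Theta$. Therefore
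\begin{equation}\label{eq:norm}
\|\tilde\ell\|\le(r+1)M\Theta+|u|\le2(r+2)\,R\,\Theta\,(1+|u|^2)^{1/2}.
\end{equation}
A matrix with $r+1$ columns of the form $p(x)$ is the product of $\left(\begin{smallmatrix}1&0\\0&A\end{smallmatrix}\right)$ and a matrix with entries $\pm1$. The Cauchy--Binet formula and Hadamard's inequality give
\[
\Theta\le(r+1)^{(r+1)/2}\sum_{I\in\mathcal B}|\det A_I|
\le(r+1)^{(r+1)/2}\,|\mathcal B|^{1/2}\det(AA^\top)^{1/2},
\]
where the second step uses $\sum_I(\det A_I)^2=\det(AA^\top)$. By Proposition~\ref{prop:bases} and \eqref{eq:inverse-collision} we have $|\mathcal B|^{1/2}\le2\cdot4^k$. Moreover, $r\le2k$ implies $(r+1)^{(r+1)/2}\le C^kk^{r/2}$. Inserting these bounds and \eqref{eq:inverse-det} into \eqref{eq:norm}, we find
\[
\|\tilde\ell\|\le C^kR\,k^{r/2}\,k^{(k-r)/2}=C^kk^{k/2}R.\qedhere
\]
\end{proof}

\subsection{Estimates for the Chow distance}

\begin{theorem}\label{thm:chow}
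Let $f$ be a halfspace on $\cube{n}$, and let $g\colon\cube{n}\to[-1,1]$ satisfy $\dist(f,g)\ge\eps$. Then
\[
|\chi(f)-\chi(g)|\ge C^{-k}k^{-k/2}.
\]
\end{theorem}

\begin{proof}
We use Proposition~\ref{prop:representation} with $k+1$ in place of $k$. With an absolute constant $C_0\ge1$ and
\[
\Lambda=C_0^kk^{k/2}R,\qquad\eta=2e^{-R^2/2},
\]
it provides $\tilde\ell$ such that $\|\tilde\ell\|\le\Lambda$, $\Psi(0)\le\eta$, and $\Psi(1)\le\eps/2+\eta$. Choose $R=C_1k$, with the absolute constant $C_1$ so large that $\sqrt\eta\le\eps/(8\Lambda)$ for all $k\ge6$. Then $\Psi(1)\le3\eps/4$; in particular $\tilde\ell\ne0$. Proposition~\ref{prop:growth} with $t=1$ gives
\[
|\chi(f)-\chi(g)|\ge\frac{\eps}{2\Lambda}-\frac{\eps}{4\Lambda}=\frac{\eps}{4\Lambda}\ge C^{-k}k^{-k/2}.\qedhere
\]
\end{proof}

\subsection{Estimates for integer weights}

\begin{theorem}\label{thm:weights}
For every halfspace $f$ on $\cube{n}$ there is an affine function $L$ with integer coefficients such that
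\[
\PP(f\ne\sign L)\le\eps\qquad\text{and}\qquad\|L\|\le C^kk^{k/2}\sqrt n.
\]
\end{theorem}

\begin{proof}
Let $R=2\sqrt k$, so that $2e^{-R^2/2}\le\eps/4$. Proposition~\ref{prop:representation}, with $k+2$ in place of $k$, yields $\tilde\ell$ with $\|\tilde\ell\|\le C^kk^{k/2}$ and $\PP(f\tilde\ell<1)\le\eps/2$. Put $\lambda=R\sqrt n$, and obtain $L$ from $\lambda\tilde\ell$ by rounding each coefficient to a nearest integer. Then $L-\lambda\tilde\ell=e_0+e\cdot x$ with $|e_0|\le1/2$ and $|e|\le\sqrt n/2$. By Lemma~\ref{lem:standard}(i),
\[
|L-\lambda\tilde\ell|\le\tfrac12+\tfrac\lambda2<\lambda
\]
with probability at least $1-\eps/4$. Wherever this holds and $f\tilde\ell\ge1$, we have $fL>0$. Finally, $\|L\|\le\lambda\|\tilde\ell\|+\sqrt n\le C^kk^{k/2}\sqrt n$.
\end{proof}

\section{Examples}\label{sec:examples}

We show that both theorems are optimal up to the value of $C$. The examples rest on the following known result.

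\begin{proposition}[H{\aa}stad \cite{Hastad} for powers of two, Alon and Vu \cite{AV} in general]\label{prop:hastad}
For every $m\ge1$ there is a halfspace $h$ on $\cube{m}$ such that each affine function $L$ with integer coefficients and $hL>0$ satisfies $\|L\|\ge C^{-m}m^{m/2}$.
\end{proposition}

Let $\ell$ be a real affine function with $h\ell\ge1$; in particular $\|\ell\|\ge1$. Rounding the coefficients of $(m+1)\ell$ changes its values by at most $(m+1)/2$. This gives an integral $L$ with $hL>0$ and $\|L\|\le2(m+1)\|\ell\|$. Consequently,
\begin{equation}\label{eq:margin}
h\ell\ge1\ \text{ on }\cube{m}\quad\Longrightarrow\quad\|\ell\|\ge C^{-m}m^{m/2}.
\end{equation}

\subsection{Example with a small Chow distance}

The corresponding statement with an unspecified constant in the exponent is due to \cite{DDFS}. A direct duality argument retains the constant $\frac12$.

\begin{theorem}\label{thm:ex-chow}
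There are a halfspace $f$ and a function $g$ with values in $\{-1,1\}$ such that $\dist(f,g)\ge\eps$ and $|\chi(f)-\chi(g)|\le C^kk^{-k/2}$.
\end{theorem}

\begin{proof}
Let $m=\lfloor k\rfloor$, and let $h$ be as in Proposition~\ref{prop:hastad}. Let
\[
q=\sum_{x\in\cube{m}}\mu(x)\,h(x)\,(1,x),\qquad\mu\ge0,\quad\sum_x\mu(x)=1,
\]
be the point of least norm in the convex hull of the vectors $h(x)(1,x)$. It is nonzero, because $h$ has a switching function. Minimality implies $h(x)\,q\cdot(1,x)\ge|q|^2$ for all $x$. Applying \eqref{eq:margin} to $\ell(x)=q\cdot(1,x)/|q|^2$, we obtain $|q|\le C^mm^{-m/2}$.

We add $N$ variables $y$ and set $f(x,y)=h(x)$. For each $x$ choose a set $T_x=-T_x\subset\cube{N}$ whose density lies in $[\mu(x),\mu(x)+2^{1-N}]$. Define $g(x,y)=-h(x)$ for $y\in T_x$, and $g(x,y)=h(x)$ otherwise. Then $\dist(f,g)\ge2^{-m}\ge\eps$. The components of $\chi(f)-\chi(g)$ that belong to $y$ vanish by symmetry. The remaining ones converge to $2^{1-m}q$ as $N\to\infty$. Any sufficiently large $N$ therefore gives the assertion.
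\end{proof}

\subsection{Example with large integer weights}

Lower bounds of order $\sqrt n$ and of order $2^{ck\log k}$ are known separately \cite{Servedio}. The next example shows that the two effects multiply.

\begin{theorem}\label{thm:ex-weights}
For $n\ge k$ we have $W(n,\eps)\ge C^{-k}k^{k/2}\sqrt n$.
\end{theorem}

\begin{proof}
Set $m=\lfloor k\rfloor-5\ge1$ and $N=n-m-1\ge4$; note that $n\le kN$. Let $h$ be as in Proposition~\ref{prop:hastad}, let $\ell_0$ be affine with $h\ell_0\ge1$, and fix $x^0\in\cube{m}$. For $(x,s,y)\in\cube{m}\times\{-1,1\}\times\cube{N}$ define
\[
f(x,s,y)=\sign\Big(\ell_0(x)-\frac{1+s}2\,\ell_0(x^0)+\frac1{2N}\sum_{i=1}^Ny_i\Big).
\]
Then $f(x,-1,y)=h(x)$ and $f(x^0,1,y)=\sign\sum_iy_i$. Suppose that $L$ has integer coefficients and $\PP(f\ne\sign L)\le\eps$. Denote by $u\in\Z^N$ its coefficients of $y$. For each fixed $(x,s)$, the conditional probability of an error is at most $2^{m+1}\eps\le1/16$.

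We claim that the support $I$ of $u$ has more than $N/16$ elements. Assume the contrary, and put $S_1=\sum_{i\in I}y_i$, $S_2=\sum_{i\notin I}y_i$, and $\tau=\frac12(N-|I|)^{1/2}$. Lemma~\ref{lem:standard}(ii) and Chebyshev's inequality give
\[
\PP(|S_2|>|S_1|)\ge\PP(|S_2|\ge\tau)\,\PP(|S_1|<\tau)\ge\frac3{16}\cdot\frac{11}{15}>\frac18.
\]
On this event, reversing all $y_i$ with $i\notin I$ changes $f(x^0,1,y)$ but not $L$. The conditional error at $(x^0,1)$ then exceeds $1/16$, a contradiction. Since $u$ is integral, the claim implies $|u|\ge\sqrt N/4$.

Next, write $L(x,-1,y)=\ell(x)+u\cdot y$. If $h(x)\ell(x)<|u|/2$ for some $x$, then by Lemma~\ref{lem:standard}(ii) the conditional error at $(x,-1)$ is at least $3/32>1/16$. Hence $h\ell\ge|u|/2$ everywhere, and \eqref{eq:margin} yields
\[
\sqrt2\,\|L\|\ge\|\ell\|\ge\tfrac12|u|\,C^{-m}m^{m/2}.
\]
The assertion follows from $|u|\ge\frac14\sqrt{n/k}$ and $k-6<m\le k$.
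\end{proof}

Theorems~\ref{thm:chow} and~\ref{thm:ex-chow} together prove \eqref{eq:main-delta}, and Theorems~\ref{thm:weights} and~\ref{thm:ex-weights} prove \eqref{eq:main-W}.

\appendix
\section{Probabilistic estimates and a lattice identity}

\begin{lemma}\label{lem:standard}
Let $u\in\R^n$, $t\in\R$, and $R>0$.
\begin{enumerate}
\item[(i)] $\PP(|u\cdot x|>R|u|)\le2e^{-R^2/2}$.
\item[(ii)] $\PP(u\cdot x\ge|u|/2)=\PP(u\cdot x\le-|u|/2)\ge3/32$.
\item[(iii)] If $|u_i|>1$ for all $i$, then $\PP(|u\cdot x-t|\le1)\le n^{-1/2}$.
\item[(iv)] If $u\ne0$ and $|u_i|\le1$ for all $i$, then $\PP(|u\cdot x-t|\le1)\le C/|u|$.
\item[(v)] For $p\in[0,1]$ we have $-p\log_2p-(1-p)\log_2(1-p)\le2\sqrt{p(1-p)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Hoeffding's inequality. Part (ii) is the Paley--Zygmund inequality for $(u\cdot x)^2$, combined with $\E(u\cdot x)^4\le3|u|^4$ and symmetry. Part (iii) follows from the bound $2^{-n}\binom n{\lfloor n/2\rfloor}$ of Erd\H{o}s \cite{Erdos}. Part (iv) follows from the Berry--Esseen theorem, since $\sum_i|u_i|^3\le|u|^2$. For (v), the left-hand side is even bounded by $(4p(1-p))^{1/\ln4}$; see \cite{Topsoe}.
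\end{proof}

\begin{lemma}\label{lem:projection}
Let $P$ be a linear map from $\R^n$ to a Euclidean space, with operator norm at most one and rank at most $d$. Then $\E\exp(|Px|^2/4)\le2^{d/2}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a standard Gaussian vector in the target space, independent of $x$, and let $\sigma_i$ be the nonzero singular values of $P$. Using $\cosh s\le e^{s^2/2}$, we compute
\[
\E\,e^{|Px|^2/4}=\E\,e^{P^\top\gamma\cdot x/\sqrt2}\le\E\,e^{|P^\top\gamma|^2/4}=\prod_i(1-\sigma_i^2/2)^{-1/2}\le2^{d/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lattice}
If $U\subset\R^n$ is spanned by integer vectors, then the lattices $U\cap\Z^n$ and $U^\perp\cap\Z^n$ have the same covolume in their respective spans.
\end{lemma}

\begin{proof}
This is classical. A basis of $U\cap\Z^n$ extends to a basis of $\Z^n$. Hence the orthogonal projection of $\Z^n$ onto $U^\perp$ is a lattice whose covolume is the reciprocal of that of $U\cap\Z^n$. Its dual lattice in $U^\perp$ is $U^\perp\cap\Z^n$, and dual lattices have reciprocal covolumes.
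\end{proof}

\section{Algorithmic consequences}

The stability estimate enters the reconstruction method of \cite{DDFS} only through the choice of an accuracy parameter. We recall their result.

\begin{proposition}[\cite{DDFS}]\label{prop:algorithm}
There is a randomized algorithm with the following property. Given $\eta>0$ and a vector $\zeta$ with $|\zeta-\chi(f)|\le\eta$ for some $f\colon\cube{n}\to\{-1,1\}$, it returns with probability at least $9/10$ an affine function $\ell$ whose truncation $g=\max\{-1,\min\{1,\ell\}\}$ satisfies $|\chi(f)-\chi(g)|\le6\eta$. Its running time is $\widetilde O(n^2)\,\eta^{-O(1)}$.
\end{proposition}

\begin{corollary}
Suppose that the vector of Chow parameters of a halfspace $f$ is known up to the Euclidean error $C^{-k}k^{-k/2}$. Then a halfspace $f^*$ with $\PP(f\ne f^*)\le\eps$ can be computed, with probability at least $9/10$, in time $\widetilde O(n^2)\,(1/\eps)^{O(\log\log(1/\eps))}$.
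\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:algorithm} with $\eta=C^{-k}k^{-k/2}$. For large $C$, Theorem~\ref{thm:chow} with $k+1$ in place of $k$ shows that $\dist(f,g)<\eps/2$. Set $f^*=\sign\ell$. Wherever $f\ne f^*$ we have $|f-g|\ge1$, so $\PP(f\ne f^*)\le\E|f-g|<\eps$.
\end{proof}

\end{document}
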